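\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{theoremin}{Theorem}
\newtheorem{lemmain}{Lemma}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\title{K\"ahler Ricci flow on Fano orbifolds and a Li--Yau inequality on line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of B.~Wang's theorems that the K\"ahler Ricci flow on a Fano
orbifold surface is tamed, and that a tamed flow converges when Tian's invariants
$\alpha_{\nu,1},\alpha_{\nu,2}$ are large enough. The argument works in every
dimension. Its main step is a Li--Yau inequality for sections of a positive line
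bundle, which gives an effective lower bound for the Bergman function. No
pseudolocality, Gromov--Hausdorff limit or tangent cone is needed.
\end{abstract}

\tableofcontents

\section{Introduction}

Tian~\cite{T90,T91} found K\"ahler Einstein (KE) metrics on Fano surfaces in two
steps. A uniform lower bound for the Bergman function, the partial $C^0$ estimate,
compares the K\"ahler potential with an algebraic one. The invariants
$\alpha_{\nu,k}$ then control the algebraic potential. Chen and Wang~\cite{CW1}
carried out both steps along the K\"ahler Ricci flow
\begin{equation}\label{flow}
 \partial_t\omega_t=\omega_t-\Ric(\omega_t),\qquad \omega_0\in 2\pi c_1(Y),\quad 0\le t<\infty,
\end{equation}
and Wang~\cite{W} extended their work to orbifolds with finitely many singular
points. For the first step he proved an orbifold pseudolocality theorem and a weak
compactness theorem for orbifold Ricci flows, and then compared holomorphic sections
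on the flow with those on its limits.

Is it necessary to understand these limits in order to bound the Bergman function?
We show that it is not, and prove the two main theorems of~\cite{W} in the following
form. Throughout, $n=\dim_{\mathbb C}Y$.

\begin{theoremin}\label{thm:conv}
Let $Y$ be a Fano orbifold, and let the flow \eqref{flow} be tamed by $\nu$. If
\begin{equation}\label{crit}
 \frac1{\alpha_{\nu,1}}+\frac{n-1}{\alpha_{\nu,2}}<n+1,
\end{equation}
then $\omega_t$ converges smoothly and exponentially fast to a KE metric. In
particular, this holds in each of the two cases
\begin{itemize}
\item $\alpha_{\nu,1}>\frac n{n+1}$;
\item $\alpha_{\nu,2}>\frac n{n+1}$ and
 $\alpha_{\nu,1}>\bigl(2-\frac{n-1}{(n+1)\alpha_{\nu,2}}\bigr)^{-1}$.
\end{itemize}
\end{theoremin}

\begin{theoremin}\label{thm:tamed}
For every flow \eqref{flow} on a Fano orbifold there is an integer $\nu_0$ such that
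the flow is tamed by every positive multiple of $\nu_0$.
\end{theoremin}

Theorem~1 of~\cite{W} consists of the two listed cases, and Theorem~2 of~\cite{W}
is the case $n=2$ of Theorem~\ref{thm:tamed}.

Here are the definitions. For a Hermitian holomorphic line bundle $(L,h)$ on
$(Y,\omega)$, the Bergman function is
\[
 \rho_\nu(x)=\sum_\beta|S_\beta|^2(x)
 =\sup\{|S|^2(x): S\in H^0(Y,L^\nu),\ \|S\|_{L^2}\le1\},
\]
where $\{S_\beta\}$ is an orthonormal basis. We write $\rho_\nu(\omega)$ when
$L=K_Y^{-1}$ and $h=\det g$. The flow is \emph{tamed by $\nu$} if
$\log\rho_\nu(\omega_t)$ is bounded on $Y\times[0,\infty)$. Fix a metric $h_0$ on
$K_Y^{-1}$ with curvature $\omega_0$. Then $\alpha_{\nu,k}$ is the supremum of those
$\alpha$ for which
\[
 \int_Y\bigl(|S_0|_{h_0^\nu}^2+\dots+|S_{k-1}|_{h_0^\nu}^2\bigr)^{-\alpha/\nu}\omega_0^n
\]
is bounded uniformly over orthonormal $k$-tuples in $H^0(Y,K_Y^{-\nu})$. It does not
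depend on the smooth reference metrics.

Following K.~Zhang~\cite{Zk}, we use Yau's theorem to replace $\omega_t$ by a metric
of positive Ricci curvature. This reduces Theorem~\ref{thm:tamed} to a statement
about a single metric.

\begin{theoremin}\label{thm:berg}
Let $(Y,\omega)$ be a compact K\"ahler orbifold, and let $(L,h)$ have curvature
$\omega$. Suppose that $\Ric\ge0$, $\lambda_1(-\Delta)\ge\lambda>0$ and
$\Vol(Y)\ge v>0$. There is an integer $\nu_0=\nu_0(n,\lambda,v)$ such that
$|\log\rho_\nu|\le C(n,\lambda,v,\nu)$ for every positive multiple $\nu$ of $\nu_0$.
\end{theoremin}

The constants can be computed from the proof. The key is the next inequality, in
which $\nabla'$ and $\nabla''$ are the $(1,0)$ and $(0,1)$ parts of the Chern
connection.

\begin{lemmain}\label{lem:key}
Let $(Y,\omega)$ be a compact K\"ahler orbifold with $\Ric\ge0$, and let $(L,h)$ have
curvature $\omega$. Let a function $K>0$ and a section $H$ of $L^\nu$ be smooth
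solutions of the heat equation on $Y\times[0,\infty)$, with $|H|\le K$. Put
\[
 W=\gamma_+\nabla''H+\gamma_-\nabla'H-tH\,d\log K,\qquad
 \gamma_\pm(t)=\pm\frac{e^{\pm2\nu t}-1}{2\nu}.
\]
Then, for $t>0$,
\begin{equation}\label{key}
 |W|^2\le 2t^2K^2\Bigl(\Delta\log K+\frac nt\Bigr).
\end{equation}
\end{lemmain}

For $H=0$ this is the inequality of Li and Yau~\cite{LY}. Both sides vanish for the
Gaussian and the Mehler kernel on $\mathbb C^n$, and this determines $\gamma_\pm$.
The proof of Theorem~\ref{thm:berg} has three ingredients.
\begin{itemize}
\item For heat kernels, the integral of the right side of \eqref{key} is, up to a
power of $t$, the derivative of a bounded monotone function. So $W$ is small at
some time.
\item If $W$ is small and $\nu t\ge n$, then a definite part of $H$ is holomorphic,
provided that $H$ itself is not small.
\item The Li--Yau inequality on the circle bundle shows that $H$ is not small for
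some bounded $\nu$.
\end{itemize}

We compare this with earlier work. On manifolds, tamedness was proved for $n\le3$
in~\cite{TZ,Ji}, and in general through the structure theories of~\cite{CW2,Ba}.
The shortest route known to us is that of Zhang~\cite{Zk}. After the reduction
above, he applies the theorem of Liu and Sz\'ekelyhidi~\cite{LS}, which contains the
manifold case of Theorem~\ref{thm:berg}. That theorem extends the work of Donaldson
and Sun~\cite{DS}. It rests on Cheeger--Colding theory, on an
$\epsilon$-regularity theorem, and on transplanting sections from tangent cones. The
recent estimate of Guo, Song and Sturm~\cite{GSS} for singular spaces uses RCD theory
and two-sided Ricci bounds. Sections~\ref{sec:LY} and~\ref{sec:berg} replace this
machinery. Our choice of time plays the part of the choice of a conical scale, and
the circle bundle plays the part of the holonomy argument in~\cite{DS}.

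The use of Mehler's kernel as a model for high powers of a line bundle goes back to
Bismut~\cite{Bi}, and Li--Yau inequalities on Sasakian manifolds appear in~\cite{BG}.
We have not found Lemma~\ref{lem:key} in the literature. The proof of
Theorem~\ref{thm:conv} follows Tian's strategy~\cite{T91,CW1}, with his estimate for
the second eigenvalue obtained by one integration by parts. For the continuity method
on manifolds, the form \eqref{crit} of the criterion is in Macbeth~\cite{Mac}. The
pseudolocality and compactness theorems of~\cite{W} are neither used nor reproved.

Section~\ref{sec:not} fixes notation and lists the results we quote.
Section~\ref{sec:LY} proves Lemma~\ref{lem:key}, and Section~\ref{sec:berg} proves
Theorem~\ref{thm:berg}. Section~\ref{sec:flow} proves Theorems~\ref{thm:tamed}
and~\ref{thm:conv}. Section~\ref{sec:app} records the consequence for KE metrics.

\section{Notation and Standard Facts}\label{sec:not}

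Orbifolds are compact, connected, effective and without boundary. Their
singularities need not be isolated. Bundles and smoothness are understood in
uniformizing charts, so the maximum principle and Stokes' theorem hold as usual.

We write $\omega=g(J\cdot,\cdot)$, $dv=\omega^n/n!$ and $V=\Vol(Y)$. The operator
$\Delta=-\nabla^*\nabla$ is the Riemannian connection Laplacian, so
$\operatorname{tr}_\omega\ddb f=\frac12\Delta f$. Put $\square=\partial_t-\Delta$.
The curvature of $h$ is $-\ddb\log h$. An unmarked $\|\cdot\|$ is the $L^2$ norm.
For $\omega\in2\pi c_1(Y)$, the Ricci potential $u$ is defined by
\[
 \Ric(\omega)+\ddb u=\omega,\qquad \int_Ye^{-u}dv=V.
\]
Thus $e^{-u}\det g$ has curvature $\omega$, and the scalar curvature is
$R=2n-\Delta u$.

We quote the following classical facts. For (C) and (D) the references treat
orbifolds. The others follow from local computations and estimates, Stokes' theorem,
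Hodge theory and the maximum principle, so their proofs are the same on orbifolds.

\begin{enumerate}
\item[(A)] \emph{Bochner--Kodaira and H\"ormander}~\cite{De}. Let $(L,h)$ have
curvature $\omega$. Every smooth section $s$ of $L^\nu$ satisfies
$\|\nabla's\|^2=\|\nabla''s\|^2+n\nu\|s\|^2$. Hence $H^0(Y,L^\nu)$ is the
$n\nu$-eigenspace of $-\Delta$. If $\Ric\ge0$, the orthogonal projection $\Pi$ onto
it satisfies $\|s-\Pi s\|^2\le\nu^{-1}\|\nabla''s\|^2$.

\item[(B)] \emph{Futaki's inequality}~\cite{Fu}. If $\omega\in2\pi c_1(Y)$ and $f$ is
real with $\int fe^{-u}dv=0$, then $2\int f^2e^{-u}dv\le\int|\nabla f|^2e^{-u}dv$.
Equality forces $\nabla f$ to be real holomorphic. In particular,
$\lambda_1(-\Delta)\ge2e^{-\osc u}$.

\item[(C)] At a regular point $\xi$ of a Riemannian orbifold of real dimension $m$,
the heat kernel satisfies $(4\pi t)^{m/2}p_t(\xi,\xi)\to1$ as $t\to0$~\cite{DGGW}.

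\item[(D)] \emph{Yau's theorem}~\cite{Y,Fa}. If $F$ is smooth and
$\int e^F\omega^n=\int\omega^n$, there is a K\"ahler metric $\omega+\ddb\psi$ with
volume form $e^F\omega^n$.

\item[(E)] \emph{Perelman's monotonicity}~\cite{P}. In real dimension $2n$, let
\[
 \mu(g,\tau)=\inf_{\|f\|=1}\int\bigl(\tau(4|\nabla f|^2+Rf^2)-f^2\log f^2\bigr)dv
 -n\log(4\pi\tau)-2n.
\]
Along $\partial_sg=-2\Ric$, the function $\mu(g(s),\tau_0-s)$ is nondecreasing. For a
fixed metric, $\inf_{0<\tau\le1}\mu(g,\tau)>-\infty$ by the Sobolev inequality.

\item[(F)] \emph{Higher order estimates}~\cite{Y,Cao,PSS}. Write
$\omega_\varphi=\omega_0+\ddb\varphi$. Suppose that
$\partial_t\varphi=\log(\omega_\varphi^n/\omega_0^n)+\varphi+u_0$ on $[0,\infty)$,
with $\varphi$ and $\partial_t\varphi$ bounded. Then the metrics $\omega_\varphi$ are
uniformly equivalent to $\omega_0$ and bounded in every $C^k$.
\end{enumerate}

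\section{Li--Yau Inequalities}\label{sec:LY}

If $K>0$ solves $\square K=0$ and $\ell=\log K$, Bochner's formula gives
\begin{equation}\label{boch}
 \frac{|\nabla K|^2}K=\Delta K-K\Delta\ell,\qquad
 \square\frac{|\nabla K|^2}K=-\square(K\Delta\ell)
 =-2K\bigl(|\nabla^2\ell|^2+\Ric(\nabla\ell,\nabla\ell)\bigr).
\end{equation}
The estimates of this section are proved for solutions that are smooth at $t=0$. They
pass to heat kernels by shifting time by $\delta$ and letting $\delta\to0$.

\subsection{The Scalar Inequality}

The next lemma is well known on manifolds~\cite{LY,CY}.

\begin{lemma}\label{lem:scalar}
Let $\xi$ be a regular point of a Riemannian orbifold of real dimension $m$ with
$\Ric\ge-\kappa$, where $\kappa\ge0$. For $2\kappa t\le1$,
\[
 \frac d{dt}\log\bigl(t^{m/2}p_t(\xi,\xi)\bigr)\ge-2m\kappa,\qquad
 p_t(\xi,\xi)\ge e^{-m}(4\pi t)^{-m/2}.
\]
\end{lemma}

\begin{proof}
Put $G=|\nabla K|^2/K$. By \eqref{boch} and $|\nabla^2\ell|^2\ge(\Delta\ell)^2/m$,
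\[
 \square(e^{-2\kappa t}t^2G)
 \le e^{-2\kappa t}\Bigl(2t\Delta K-2tK\Delta\ell-\frac2mt^2K(\Delta\ell)^2\Bigr)
 \le 2te^{-2\kappa t}\Delta K+\frac m2K.
\]
Both $K$ and $\Delta K$ solve the heat equation. The maximum principle therefore gives
\[
 0\le e^{-2\kappa t}t^2G\le\Bigl(\int_0^t2se^{-2\kappa s}ds\Bigr)\Delta K+\frac m2tK.
\]
Hence $\partial_t\log K\ge-\frac m{2t}e^{2\kappa t}\ge-\frac m{2t}-2m\kappa$ when
$2\kappa t\le1$. This proves the first claim. Integrate it and use (C) for the second.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}

Put $\theta=H/K$ and $E=\nabla^2\ell+g/(2t)$. By \eqref{boch}, the function
$Z=t^2K\Delta\ell+ntK$ satisfies
\begin{equation}\label{Z}
 \square Z\ge2t^2K|\nabla^2\ell|^2+2tK\Delta\ell+nK=2t^2K|E|^2.
\end{equation}

We next compute the evolution of $W$. The curvature tensor $F=-i\nu\omega$ of $L^\nu$
is parallel, so commuting derivatives in a real orthonormal frame gives
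$((\square+\Ric)\nabla H)_k=-2F_{jk}\nabla_jH$. Splitting into types,
\[
 (\square+\Ric)\nabla'H=2\nu\nabla'H,\qquad(\square+\Ric)\nabla''H=-2\nu\nabla''H.
\]
Since $\dot\gamma_\pm\mp2\nu\gamma_\pm=1$, it follows that
\[
 (\square+\Ric)(\gamma_+\nabla''H+\gamma_-\nabla'H)=\nabla H.
\]
Also $(\square+\Ric)d\ell=d|\nabla\ell|^2=2\nabla^2\ell(\nabla\ell)$ and
$K\nabla\theta=\nabla H-H\,d\ell$. Therefore
\[
 (\square+\Ric)(tH\,d\ell)=H\,d\ell-2tK\,\nabla^2\ell(\nabla\theta)
 =\nabla H-2tK\,E(\nabla\theta).
\]
Subtracting the last two formulas, we obtain
\begin{equation}\label{W}
 (\square+\Ric)W=2tK\,E(\nabla\theta).
\end{equation}

For a section $w$ of a Hermitian bundle and a function $f>0$, we have
\begin{equation}\label{quot}
 \square\frac{|w|^2}f=\frac{2\operatorname{Re}\langle\square w,w\rangle}f
 -\frac{|w|^2}{f^2}\square f-2f\Bigl|\nabla\frac wf\Bigr|^2.
\end{equation}
Let $U=2K-|H|^2/K$. Then $K\le U\le2K$, and \eqref{quot} gives
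$\square U=2K|\nabla\theta|^2$. Apply \eqref{quot} to $W$ and $U$, using \eqref{W},
$\Ric\ge0$ and \eqref{Z}:
\[
 \square\frac{|W|^2}U\le4tK|E|\frac{|\nabla\theta||W|}U
 -2K\Bigl(\frac{|\nabla\theta||W|}U\Bigr)^2\le2t^2K|E|^2\le\square Z.
\]
Both $|W|^2/U$ and $Z$ vanish at $t=0$. The maximum principle gives
$|W|^2\le UZ\le2KZ$, which is \eqref{key}.\qed

\section{Lower Bound for the Bergman Function}\label{sec:berg}

In this section we assume the hypotheses of Theorem~\ref{thm:berg} and fix a regular
point $x$. Constants depend only on $n,\lambda,v$.

\subsection{Holomorphic Sections from the Heat Kernel}

Let $\{s_j\}$ be an orthonormal basis of eigensections of $-\Delta$ on $L^\nu$, with
eigenvalues $e_j$. Set
\[
 k_\nu(t)=\sum_je^{-e_jt}|s_j(x)|^2\qquad(\nu\ge0).
\]
This function is nonincreasing and log-convex. Let $K_t$ be the scalar heat kernel
based at $x$. Let $H_t$ be the heat kernel of $L^\nu$ applied to a unit vector over
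$x$. By Kato's inequality $|H_t|\le K_t$. Together with (A), this gives
\begin{equation}\label{spec}
 k_\nu\le k_0,\quad\|K_t\|^2=k_0(2t),\quad\|H_t\|^2=k_\nu(2t),\quad
 \|\Pi H_t\|^2=e^{-2n\nu t}\rho_\nu(x).
\end{equation}

By Lemma~\ref{lem:scalar} with $\kappa=0$, the function $t^nk_0(t)$ is nondecreasing.
Choose $T\ge1$ with $e^{-\lambda T}\le2^{-n-1}$. The spectral expansion gives
\[
 k_0(2T)-V^{-1}\le2^{-n-1}k_0(T)\le\tfrac12k_0(2T).
\]
So $k_0(2T)\le2/v$. With $A=2(2T)^n/v$, we conclude that
\begin{equation}\label{upper}
 t^nk_\nu(t)\le A\quad(0<t\le2),\qquad
 \rho_\nu(x)\le e^{n\nu}k_\nu(1)\le Ae^{n\nu}.
\end{equation}
In particular, $\Phi(t)=t^nk_0(2t)$ is nondecreasing, and $0\le\Phi\le A$ on $(0,1]$.

\begin{proposition}\label{prop:hol}
If $\nu t\ge n$, then
\[
 t^n\rho_\nu(x)\ge\tfrac23\,t^nk_\nu(2t)-11\,t\,\Phi'(t).
\]
\end{proposition}

\begin{proof}
Integrating \eqref{key} gives
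\[
 \|W\|^2\le2t^2\int_Y\Bigl(2K\Delta K+\frac ntK^2\Bigr)dv=2t^{2-n}\Phi'(t).
\]
Since $\ell$ is real, $|\partial\ell|=|\bar\partial\ell|$. Comparing the two types in
$W$, we get
\[
 \gamma_+\|\nabla''H\|\le\|tH\bar\partial\ell\|+\|W^{0,1}\|
 \le\gamma_-\|\nabla'H\|+\sqrt2\,\|W\|.
\]
Now $\gamma_+\ge t$, and $2(\gamma_-/\gamma_+)^2=2e^{-4\nu t}\le\frac1{4n}$. Square the
last inequality and use (A):
\[
 \|\nabla''H\|^2\le\frac1{4n}\bigl(\|\nabla''H\|^2+n\nu\|H\|^2\bigr)+8t^{-n}\Phi'(t).
\]
Thus $\|\nabla''H\|^2\le\frac\nu3\|H\|^2+11t^{-n}\Phi'(t)$. By (A) and $\nu^{-1}\le t$,
\[
 \|H-\Pi H\|^2\le\tfrac13\|H\|^2+11t^{1-n}\Phi'(t).
\]
The claim follows from $\|\Pi H\|^2=\|H\|^2-\|H-\Pi H\|^2$ and \eqref{spec}.
\end{proof}

\subsection{Choice of the Power}

\begin{proposition}\label{prop:circle}
There are constants $a\in(0,1]$, $c_0>0$ and $N_0$ with the following property. For
each integer $q\ge1$, put $s=a/q$. Then $s^nk_{jq}(s)\ge c_0$ for some
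$j\in\{1,\dots,N_0\}$.
\end{proposition}

\begin{proof}
Let $P$ be the unit circle bundle of $L^q$, and let $\eta$ be its connection form, so
that $d\eta=\pm q\omega$. Give $P$ the metric $g+r^2\eta^2$ with $r=\sqrt s/a$. The
fibres are geodesics of length $2\pi r$. By O'Neill's formulas~\cite[Ch.~9]{Be}, the
Ricci tensor of $P$ equals $\Ric-\frac12r^2q^2g$ on horizontal vectors and is
positive on vertical vectors. Its mixed part vanishes because $\omega$ is parallel.
Hence
\[
 \Ric_P\ge-\tfrac12r^2q^2=-\frac1{2s}.
\]

The $j$-th Fourier mode along the fibres consists of the sections of $L^{-jq}$. On it,
the Laplacian of $P$ acts as $\Delta-j^2/r^2$. The bundles $L^{\pm jq}$ are complex
conjugates, and $s/r^2=a^2$. So at a point $\xi$ over $x$, Lemma~\ref{lem:scalar} gives
\[
 \frac1{2\pi r}\sum_{j\in\mathbb Z}e^{-a^2j^2}k_{|j|q}(s)=p_s(\xi,\xi)
 \ge e^{-2n-1}(4\pi s)^{-n-\frac12}.
\]
Equivalently, for a constant $c_0>0$ depending only on $n$,
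\[
 a\sum_{j\in\mathbb Z}e^{-a^2j^2}s^nk_{|j|q}(s)\ge4c_0.
\]
By \eqref{upper}, each $s^nk_{|j|q}(s)$ is at most $A$. Take $a=\min\{1,c_0/A\}$, so
that the term $j=0$ contributes at most $c_0$. Choose $N_0$ so that the terms
$|j|>N_0$ contribute at most $c_0$. The remaining terms contribute at least $2c_0$,
while $a\sum_{j\ne0}e^{-a^2j^2}\le\sqrt\pi<2$. This proves the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:berg}}

Set
\[
 c_1=c_0\Bigl(\frac{c_0}{2^nA}\Bigr)^{4(n+1)/a},\qquad\epsilon=\frac{c_1}{33}.
\]
Since $0\le\Phi\le A$ on $(0,1]$, there is $t\in[e^{-A/\epsilon},1]$ with
$t\Phi'(t)\le\epsilon$. Let $q=\lceil n/t\rceil$, so that $n\le qt\le n+1$. Take $s$
and $j$ from Proposition~\ref{prop:circle}, and put $\nu=jq$. Then
\[
 \nu t\ge n,\qquad1\le\frac ts\le\frac{n+1}a,\qquad
 \nu\le N:=\lceil N_0(n+1)e^{A/\epsilon}\rceil.
\]
By \eqref{upper}, $1\ge k_\nu(s)/k_\nu(s/2)\ge c_0/(2^nA)$. Log-convexity at the times
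$s/2<s<2t$ gives
\[
 t^nk_\nu(2t)\ge s^nk_\nu(s)\Bigl(\frac{k_\nu(s)}{k_\nu(s/2)}\Bigr)^{4t/s}\ge c_1.
\]
Proposition~\ref{prop:hol} now shows that $\rho_\nu(x)\ge c_1/3$.

The power $\nu\le N$ may depend on $x$. To remove this dependence, let $\nu_0=N!$ and
write a given multiple of $\nu_0$ as $l\nu$. Choose $S\in H^0(Y,L^\nu)$ with $\|S\|=1$
and $|S|^2(x)\ge c_1/3$. Since \eqref{upper} holds at every regular point,
$\|S^l\|^2\le(Ae^{n\nu})^{l-1}$. Hence
\[
 (c_1/3)^l(Ae^{n\nu})^{1-l}\le\rho_{l\nu}(x)\le Ae^{nl\nu}.
\]
Only finitely many $\nu$ occur, so these bounds are uniform in $x$. They extend to
singular points by continuity.\qed

\section{K\"ahler Ricci Flow on Fano Orbifolds}\label{sec:flow}

From now on $t$ is the time of the flow \eqref{flow}, and constants do not depend on
$t$.

\subsection{Estimates along the Flow}

We say that a metric has \emph{Moser constant} at most $B$ if the following holds.
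Whenever $\Lambda\ge1$ and a Lipschitz function $f\ge0$ satisfies
\begin{equation}\label{moser}
 \int_Y|\nabla f^p|^2dv\le\Lambda p^2\int_Yf^{2p}dv\quad\text{for all }p\ge1,
\end{equation}
we have $\sup f\le B\Lambda^n\int f\,dv$.

On manifolds, the next proposition follows from Perelman's estimates~\cite{ST} and the
Sobolev inequality of Q.~Zhang and Ye~\cite{Zq,Ye}. We include a proof for orbifolds.
Steps 1--3 adapt those references. Step 4 replaces Perelman's argument with annuli.

\begin{proposition}\label{prop:per}
Along the flow, $|u|$ and the Moser constant are uniformly bounded.
\end{proposition}

\begin{proof}
Let $D=\partial_t-\frac12\Delta$, $d\sigma=V^{-1}e^{-u}dv$ and $a(t)=\int u\,d\sigma$.
Direct computation gives
\[
 Du=u-a,\quad\partial_t\,d\sigma=(a-u)\,d\sigma,\quad DR=|\Ric|^2-R,\quad
 D|\nabla u|^2=|\nabla u|^2-|\nabla^2u|^2.
\]

\emph{Step 1: $u$ is bounded below.} Jensen's inequality gives $a\le0$. By (B),
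\[
 \dot a=\int\bigl(\tfrac12|\nabla u|^2-(u-a)^2\bigr)d\sigma\ge0.
\]
So $a$ is bounded. The maximum principle gives $R\ge-C$, that is, $\Delta u\le C$.
Hence $\partial_tu\le u+C_0$ and $a\ge-C_0$ for some $C_0>0$. Suppose that $u<-C_0-1$
on a nonempty open set at some time. This inequality then persists, so $a-u\ge1$
there. The $\sigma$-measure of the set grows exponentially, which is impossible.
Therefore $w=u+C_0+2\ge1$.

\emph{Step 2: $|\nabla u|^2\le Cw$.} Suppose that $|\nabla u|^2/w$ attains its maximum
$\Lambda>0$ over $Y\times[0,T]$ at a positive time. At that point
$2\nabla^2u(\nabla u)=\Lambda\nabla u$, so $|\nabla^2u|^2\ge\Lambda^2/4$. Also
\[
 0\le D(|\nabla u|^2-\Lambda w)\le\Lambda(w-u+a)-\Lambda^2/4.
\]
Thus $\Lambda\le4(C_0+2)$.

\emph{Step 3: iteration.} With $e^{-t}=1-2s$, the metrics $(1-2s)g_t$ solve the Ricci
flow in $s$. So (E) gives $\mu(g_t,\tau)\ge\mu(g_0,s+(1-2s)\tau)\ge-C$ for
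$0<\tau\le1$. Choose $C_1$ with $R+C_1\ge1$, and put
\[
 Q(f)=\int\bigl(4|\nabla f|^2+(R+C_1)f^2\bigr)dv
 =\int\bigl(4|\nabla f|^2+2f\langle\nabla f,\nabla u\rangle+(2n+C_1)f^2\bigr)dv.
\]
For $\|f\|=1$, take $\tau=1/Q(f)$. Together with Jensen's inequality, this gives
\[
 -2\log\|f\|_{L^1}\le\int f^2\log f^2\,dv\le n\log Q(f)+C.
\]
By homogeneity, $\|f\|^{2n+2}\le CQ(f)^n\|f\|_{L^1}^2$ for all $f$. If $f\ge0$ and
$Q(f^p)\le\Lambda p^2\|f^p\|^2$ for all $p\ge1$, it follows that
$\|f\|_{L^{2p}}\le(C\Lambda^np^{2n})^{1/(2p)}\|f\|_{L^p}$. Iterating over
$p=1,2,4,\dots$, we get
\begin{equation}\label{iter}
 \sup f\le C\Lambda^n\int f\,dv.
\end{equation}

\emph{Step 4: $u$ is bounded above.} For $M\in[\min w,\max w]$, let
$f=\min\{w/M,M/w\}$, so that $\sup f=1$. By Step 2, $|\nabla f^p|\le Cpf^pw^{-1/2}$
and $|\nabla u|\le Cw^{1/2}$. Hence $Q(f^p)\le Cp^2\|f^p\|^2$, and \eqref{iter} gives
\[
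 1\le C\int_Ye^{-|\log w-\log M|}\,dv.
\]
Integrating against $dM/M$ gives $\log(\max w/\min w)\le2CV$. The normalization of $u$
forces $\min u\le0$, so $w\le C$.

Step 2 now gives $|\nabla u|\le C$, so $Q(f)\le C\int(|\nabla f|^2+f^2)dv$. Thus
\eqref{iter} bounds the Moser constant.
\end{proof}

\subsection{Every Flow is Tamed}

\begin{proof}[Proof of Theorem~\ref{thm:tamed}]
The reduction is that of~\cite{Zk}. Fix $t$ and write $\omega=\omega_t$. By (D), there
is a K\"ahler metric $\hat\omega=\omega+\ddb\psi$ with $\hat\omega^n=e^{-u}\omega^n$
and $\int\psi\,dv=0$. Then
\[
 \Ric(\hat\omega)=\omega=\hat\omega-\ddb\psi.
\]
So $\hat\omega$ has positive Ricci curvature, and its Ricci potential is $\psi$ up to
a constant.

We bound $\psi$ as Yau did. For $p\ge1$,
\[
 \int\psi|\psi|^{2p-2}(\omega^n-\hat\omega^n)
 =(2p-1)\int|\psi|^{2p-2}\,i\partial\psi\wedge\bar\partial\psi\wedge
 \sum_{j=0}^{n-1}\hat\omega^j\wedge\omega^{n-1-j}.
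\]
Keep only the term $j=0$ and use $|u|\le C$. This gives
$\int|\nabla|\psi|^p|^2dv\le Cp\int|\psi|^{2p-1}dv$. The case $p=1$ and (B) give
$\|\psi\|\le C$. The function $f=\max\{|\psi|,1\}$ satisfies \eqref{moser}, so
$|\psi|\le C$.

By (B), $\lambda_1(\hat\omega)\ge2e^{-\osc\psi}\ge C^{-1}$. The volume of $\hat\omega$
is $V$, and $\hat h=e^{-u-\psi}\det g$ has curvature $\hat\omega$. Thus
Theorem~\ref{thm:berg} applies to $(\hat\omega,\hat h)$ with constants independent of
$t$. The ratios $\hat h/\det g$ and $\hat\omega^n/\omega^n$ lie between positive
constants. By the extremal description of the Bergman function,
$\log\rho_\nu(\omega_t)$ is bounded for each positive multiple $\nu$ of $\nu_0$.
\end{proof}

\subsection{Convergence of Tamed Flows}

Write $\omega=\omega_0$ and $\fint=(\int\omega^n)^{-1}\int$. For a K\"ahler metric
$\omega_\varphi=\omega+\ddb\varphi$ with $\sup\varphi=0$, put
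\[
 b_j=\fint(-\varphi)\,\omega_\varphi^j\wedge\omega^{n-j},\qquad
 \Ent=\fint\log\frac{\omega_\varphi^n}{\omega^n}\,\omega_\varphi^n.
\]
Integration by parts gives $0\le b_0\le b_1\le\dots\le b_n$. Mabuchi's
K-energy is~\cite{T00}
\begin{equation}\label{mab}
 \mathcal M=\Ent-b_n+\frac1{n+1}\sum_{j=0}^nb_j+\fint u_0(\omega_\varphi^n-\omega^n).
\end{equation}
KE metrics are critical points of $\mathcal M$, and along the flow
$\frac d{dt}\mathcal M=-\frac12\fint|\nabla u|^2\omega_t^n$.

\begin{proposition}\label{prop:C0}
Assume \eqref{crit}. Suppose that, for $\omega_\varphi$, the quantities $|u|$,
$|\log\rho_\nu(\omega_\varphi)|$, $\mathcal M$ and the Moser constant are at most $B$.
Then $|\varphi|\le C(\omega,\nu,B)$.
\end{proposition}

\begin{proof}
The metric $h_0e^{-\varphi}$ is a constant multiple of $e^{-u}\det g_\varphi$. Hence
the logarithm of its Bergman function is bounded. Diagonalize its $L^2$ inner product
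with respect to that of $(h_0,\omega)$. We obtain an orthonormal basis $\{S_\beta\}$
for the latter, and numbers $1=\mu_0\ge\mu_1\ge\dots>0$, such that
\[
 \Bigl|\varphi-\frac1\nu\log\sum_\beta\mu_\beta|S_\beta|^2\Bigr|\le C.
\]
Here the norms are those of $h_0^\nu$. No additive constant is needed, because
$\sup\varphi=0$ and $V^{-1}\le\sup|S_\beta|^2\le C$. The basis has at least two
elements, since $K_Y^{-\nu}$ is positive and has no base points. Put
$s=-\frac1\nu\log\mu_1\ge0$ and $G=\frac1\nu\log|S_0|^2$. Then
\begin{equation}\label{three}
 \varphi\ge G-C,\quad\varphi+s\ge\frac1\nu\log(|S_0|^2+|S_1|^2)-C,\quad
 \varphi\le\max\{G,-s\}+C.
\end{equation}

Choose $0<\beta_k<\alpha_{\nu,k}$, for $k=1,2$, with $1/\beta_1+(n-1)/\beta_2<n+1$. By
\eqref{three}, the integrals of $e^{-\beta_1\varphi}$ and $e^{-\beta_2(\varphi+s)}$
against $\omega^n$ are bounded. Jensen's inequality, with respect to $\omega^n$ and to
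$\omega_\varphi^n$, gives
\begin{equation}\label{jensen}
 b_0\le C,\qquad\beta_1b_n\le\Ent+C,\qquad\beta_2(b_n-s)\le\Ent+C.
\end{equation}

We claim that $b_1\ge s-C$. Take a smooth convex function $\chi$ with $\chi(y)=0$ for
$y\le-1$ and $\chi(y)=y$ for $y\ge1$. The function $G_s=\chi(G+s)-s$ is smooth, and
$\varphi-C\le G_s\le C$. Away from $\{S_0=0\}$ we have $\ddb G=-\omega$, so
\[
 \omega+\ddb G_s=(1-\chi')\,\omega+\chi''\,i\partial G\wedge\bar\partial G\ge0.
\]
This form is supported in $\{G\le1-s\}$, where $-\varphi\ge s-C$ by \eqref{three}.
Integrating by parts,
\begin{align*}
 b_1+C&\ge\fint(-G_s)\,\omega_\varphi\wedge\omega^{n-1}\\
 &=\fint(\varphi-G_s)\,\omega^n+\fint(-\varphi)(\omega+\ddb G_s)\wedge\omega^{n-1}
 \ge-b_0+s-C.
\end{align*}
The claim follows.

Now use $\mathcal M\le B$ and $\sum_jb_j\ge(n-1)b_1+b_n$ in \eqref{mab}. Together with
the claim and \eqref{jensen}, this gives
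\[
 (n+1)\Ent\le b_n+(n-1)(b_n-s)+C
 \le\Bigl(\frac1{\beta_1}+\frac{n-1}{\beta_2}\Bigr)\Ent+C.
\]
So $\Ent\le C$, and hence $b_n\le C$. Finally, $f=1-\varphi\ge1$ satisfies
$\Delta f\ge-2n$ in the metric $\omega_\varphi$. Multiplying by $f^{2p-1}$ and
integrating gives \eqref{moser} with $\Lambda=2n$. Thus $\sup f\le C(1+b_n)\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
We first check that both listed cases imply \eqref{crit}. In the first case, use
$\alpha_{\nu,2}\ge\alpha_{\nu,1}$. In the second,
\[
 \frac1{\alpha_{\nu,1}}+\frac{n-1}{\alpha_{\nu,2}}
 <2+\frac{n(n-1)}{(n+1)\alpha_{\nu,2}}\le n+1.
\]

Assume \eqref{crit}. By Propositions~\ref{prop:per} and~\ref{prop:C0}, the potentials
of $\omega_t$ have bounded oscillation. What remains is standard (compare~\cite{PSSW}).
The function
\[
 \tilde\varphi=u+c(t)-u_0-\log\frac{\omega_t^n}{\omega^n},\qquad
 c(t)=-\int_t^\infty e^{t-r}a(r)\,dr,
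\]
is a potential for $\omega_t$. It solves the equation in (F), and
$\partial_t\tilde\varphi=u+c$ is bounded. It is itself bounded, because its oscillation
is bounded and the logarithm vanishes somewhere. By (F), the family $\{\omega_t\}$ is
precompact among smooth K\"ahler metrics. So $\mathcal M$ is bounded below, and
$\fint|\nabla u|^2\omega_t^n$ is integrable and uniformly continuous in $t$. Hence
$u\to0$ smoothly, and every subsequential limit $\omega_\infty$ is KE.

We claim that $\lambda_1(\omega_\infty)>2$. Otherwise, by (B), there is a nonconstant
function $f$ whose gradient generates biholomorphisms $\tau_r$. Then
\[
 \tau_r^*\omega_\infty=\omega_\infty+\ddb\int_0^r2f\circ\tau_{r'}\,dr'.
\]
The extremal points of $f$ are fixed by $\tau_r$, so this potential has oscillation at
least $2r\osc f$. On the other hand, these metrics form a path of holomorphically
isometric KE metrics. They have the same K-energy, the same Moser constant and the
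same bound for $|\log\rho_\nu|$. This contradicts Proposition~\ref{prop:C0} for large
$r$.

By compactness, there is $\delta>0$ with $\lambda_1(\omega_t)\ge2+2\delta$ for large
$t$. Let $\bar u=V^{-1}\int u\,dv$ and $I(t)=\|u-\bar u\|^2$. For large $t$,
\[
 \dot I=-\|\nabla u\|^2+2I+\frac12\int(u-\bar u)^2\Delta u\,dv\le-\delta I.
\]
Interpolating with the uniform $C^k$ bounds, we see that $\partial_t\omega_t=\ddb u$
decays exponentially in every $C^k$. Therefore $\omega_t$ converges exponentially fast
to a KE metric.
\end{proof}

\section{Applications}\label{sec:app}

Theorems~\ref{thm:conv} and~\ref{thm:tamed} give a criterion that involves only
algebraic invariants.

\begin{corollary}
Let $Y$ be a Fano orbifold on which \eqref{crit} holds for all sufficiently divisible
$\nu$. Then the K\"ahler Ricci flow converges to a KE metric from every initial metric
in $2\pi c_1(Y)$.
\end{corollary}

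For surfaces the condition reads $1/\alpha_{\nu,1}+1/\alpha_{\nu,2}<3$. It holds, for
instance, when $\alpha_{\nu,1}\ge\frac23$ and $\alpha_{\nu,2}>\frac23$. The examples
in~\cite{W} are cubic surfaces with one ordinary double point, and del Pezzo surfaces
of degree $1$ with only $A_k$ singularities, $k\le6$. They are obtained there by
combining the two main theorems with the computations of Kosta~\cite{Ko} and
Shi~\cite{Sh}. Those computations do not involve the flow, and we do not repeat them.

\end{document}
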